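\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ver}{\mathsf{V}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\divi}{div}

\title{The $p$-torsion of a generic curve with given $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a generic point of the moduli space of smooth curves of genus $g$ and $p$-rank $f<g$ in characteristic $p$.
Pries proved that $X$ has $a$-number $1$ if $f=g-2$ or $f=g-3$, and proved the hyperelliptic analogue if $f=g-2$ and $p\geq 3$.
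We give a short proof of these theorems which needs no induction, no degeneration and no results in small genus.
It applies to every $f<g$, and so it also proves Pries's conjecture, both for $\cM_g$ and, when $p\geq 3$, for $\cH_g$.
The method is to compute the conormal space of the $p$-rank stratum at $X$.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$.
The moduli space $\cM_g$ of smooth $k$-curves of genus $g\geq 2$ is stratified by the $p$-rank, and so is the hyperelliptic locus $\cH_g$.
Write $V_{g,f}$ for the closed locus of curves whose $p$-rank is at most $f$.
Its dimension was found by Faber and van der Geer \cite{FvdG} and, for hyperelliptic curves in odd characteristic, by Glass and Pries \cite{GP}.
When $f\leq g-2$, the $p$-rank of a curve $X$ does not determine the $p$-torsion $J_X[p]$ of its Jacobian.
Pries conjectured that all generic points of $V_{g,f}\cap\cM_g$, and of $V_{g,f}\cap \cH_g$ if $p\geq 3$, have $a$-number $1$ whenever $f<g$ \cite[Conj.\ 3.6]{P}.
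This condition does determine $J_X[p]$.

The main results of \cite{P} are the cases $f=g-2$ and $f=g-3$ for $\cM_g$ and the case $f=g-2$ for $\cH_g$ \cite[Thms.\ 4.1--4.3]{P}.
They are proved by induction on the genus.
The Diaz--Looijenga bound for complete subvarieties forces a stratum to meet the boundary divisor $\Delta_0$, where one counts dimensions.
The base cases come from the Ekedahl--Oort strata of abelian surfaces and threefolds.
Further base cases have been established in small characteristic: for $\cH_3$ when $p=3,5$ \cite{EP}, for $\cH_4$ when $p=3$ \cite{Z}, and for $\cM_4$ when $p=2,3$ \cite{D1,D2}.
The induction is extended to other strata in \cite{D2}.

In this paper, we replace both the induction and the base cases by one first-order computation on the generic curve. It gives the following.

\begin{description}
\item[Theorem \ref{Tmain}:]
If $0\leq f<g$, then every generic point of $V_{g,f}\cap\cM_g$ has $p$-rank $f$ and $a$-number $1$.
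The same holds for $V_{g,f}\cap\cH_g$ if $p\geq 3$.
\item[Corollary \ref{Ca2}:]
In $\cM_g$, and in $\cH_g$ if $p\geq 3$, every component of the locus with $a$-number at least $2$ has codimension $3$.
Its generic point has $p$-rank $g-2$ and $a$-number $2$.
\end{description}

The idea is as follows.
At a generic point $X$, the conormal space $Q$ of the stratum consists of quadratic differentials.
A dimension count shows that they are all divisible by a single regular $1$-form $\omega$.
The divisor of $\omega$ is reduced, since a multiple zero could be broken up by moving within the stratum.
Finally, if a regular $1$-form $\eta$ is killed by the Cartier operator, then $\eta^2\in Q$.
So $\omega$ divides $\eta^2$, hence $\omega$ divides $\eta$, and the $a$-number is $1$.
Besides standard properties of de Rham cohomology, the proof uses only Oort's lemma that the $p$-rank drops in codimension one.

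Several ingredients have precedents.
Koblitz studied these strata by deforming the Hasse--Witt matrix to first order \cite{Ko}.
For abelian varieties, van der Geer and Katsura describe the normal space of an $a$-number stratum by the symmetric square of the kernel of the Cartier operator \cite[Prop.\ 6.2]{GK};
the relation $\eta^2\in Q$ is a version of this.
Products of $1$-forms were used to bound the codimension of loci of Jacobians with extra endomorphisms by Ciliberto and van der Geer \cite{CG} and, in characteristic $p$, by Luo and Watanabe \cite{LW}.
The deformation in Lemma \ref{Lreduced} is an infinitesimal version of a familiar construction on Riemann surfaces, in which a zero of a $1$-form is broken up while the periods stay fixed \cite{KZ,Mc}.

Section \ref{Sback} recalls the standard facts that we use.
Section \ref{Sconormal} describes $Q$ and $\omega$, and the results are deduced in Section \ref{Sresults}.
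Section \ref{Sremarks} comments on the hypotheses and on the scope of the method.

\section{Background}\label{Sback}

\subsection{Moduli spaces}\label{Smoduli}

Throughout, $g\geq 2$ and $\cS$ denotes either $\cM_g$ or, provided $p\geq 3$, $\cH_g$.
In both cases $\cS$ is a smooth irreducible Deligne--Mumford stack over $k$.

The tangent space of $\cM_g$ at a curve $X$ is $H^1(X,\cT_X)$.
By Serre duality, the cotangent space is $H^0(X,\Omega_X^{\otimes 2})$.
The tangent and cotangent spaces of $\cH_g$ are the subspaces of these fixed by the hyperelliptic involution $\iota$.
Since $\iota$ acts by $-1$ on $H^0(X,\Omega_X)$, a product of two regular $1$-forms lies in the cotangent space of $\cS$ in either case.

Let $\Gamma\subset\cS$ be an integral closed substack.
Choose an integral scheme \'etale over $\Gamma$, and let $L$ be a \emph{separable} closure of its function field.
We call the resulting curve $X/L$ the \emph{generic curve} of $\Gamma$, and write $\Omega_X$ for $\Omega^1_{X/L}$.
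The tangent space of $\Gamma$ at $X$ is $\Der_k(L)$, which has dimension $\dim\Gamma$ over $L$.
Its inclusion in the tangent space of $\cS$ is the Kodaira--Spencer map $\kappa$.
The \emph{conormal space} $Q$ is the annihilator of the image of $\kappa$ in the cotangent space of $\cS$. Thus
\[
\dim_L Q=\codim(\Gamma,\cS).
\]

\subsection{The $p$-rank, the $a$-number and group schemes}\label{Sgroup}

Over an algebraically closed field, the $p$-rank of $X$ is $f_X=\dim_{\mathbb{F}_p}\mathrm{Hom}(\mu_p,J_X)$ and the $a$-number is $a_X=\dim\mathrm{Hom}(\alpha_p,J_X)$.
Over any other field, they are computed after passing to an algebraic closure.
If $f_X<g$, then $1\leq a_X\leq g-f_X$.

For an abelian scheme over an irreducible variety, the locus where the $p$-rank is less than its generic value is empty or of pure codimension one \cite[Lemma 1.6]{O1}.
Applying this at most $g-f$ times gives
\begin{equation}\label{Epurity}
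\codim(\Gamma,\cS)\leq g-f\quad\text{for every component $\Gamma$ of $V_{g,f}\cap\cS$.}
\end{equation}

By \cite{O2}, the geometric isomorphism class of $J_X[p]$ is classified by a sequence of integers $0=\nu_0,\nu_1,\ldots,\nu_g$ with $\nu_i\leq\nu_{i+1}\leq\nu_i+1$.
Here $f_X=\max\{i:\nu_i=i\}$ and $a_X=g-\nu_g$.
If $f_X=f$ and $a_X=1$, then necessarily $\nu_i=i$ for $i\leq f$ and $\nu_i=i-1$ for $i>f$.
In the notation of \cite{P}, the group scheme with this sequence is $(\mathbb{Z}/p\oplus\mu_p)^f\oplus I_{g-f}$.

\subsection{De Rham cohomology}\label{SdR}

Let $X/L$ be as in Section \ref{Smoduli}. Put
\[
H=H^1_{\rm dR}(X/L),\qquad E=H^0(X,\Omega_X)\subset H.
\]
The cup product $\langle\ ,\ \rangle$ is a perfect alternating pairing on $H$ with $E^\perp=E$.
Up to sign, it induces Serre duality between $H/E=H^1(X,\cO_X)$ and $E$.
Each $\partial\in\Der_k(L)$ acts on $H$ through the Gauss--Manin connection, and
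$\partial\langle\alpha,\beta\rangle=\langle\nabla_\partial\alpha,\beta\rangle+\langle\alpha,\nabla_\partial\beta\rangle$.
An $L$-subspace $W\subset H$ is \emph{horizontal} if it is stable under every $\nabla_\partial$. In that case $W^\perp$ is also horizontal.

We need the \v{C}ech description of $\kappa$ and $\nabla$; see \cite{KO} and \cite[\S3]{Ka}.
Cover $X$ by two affine opens $U_0$ and $U_1$.
A class in $H$ is represented by a triple $(\alpha_0,\alpha_1,h)$ with $\alpha_i\in\Omega_X(U_i)$, $h\in\cO_X(U_0\cap U_1)$ and $\alpha_1-\alpha_0=dh$.
The coboundaries are the triples $(dh_0,dh_1,h_1-h_0)$ with $h_i\in\cO_X(U_i)$.
Lift $\partial$ to a derivation $D_i$ of $\cO_X(U_i)$, and let it act on $1$-forms by $D_i(h\,dz)=D_i(h)\,dz+h\,d(D_iz)$.
The vector field $\xi=D_1-D_0$ represents $\kappa(\partial)$.
Every representative of $\kappa(\partial)$ arises in this way, because $D_i$ can be changed by any vector field on $U_i$.
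For $\alpha\in E$,
\begin{equation}\label{EGM}
\nabla_\partial\alpha=[(D_0\alpha,\ D_1\alpha,\ \alpha(\xi))].
\end{equation}
The last entry is the image of $\nabla_\partial\alpha$ in $H^1(X,\cO_X)$. So, writing a dot for the Serre pairing,
\begin{equation}\label{EKS}
\langle\nabla_\partial\alpha,\beta\rangle=\pm\,\kappa(\partial)\cdot(\alpha\beta)\qquad\text{for }\alpha,\beta\in E.
\end{equation}

Identify $H$ with $H^1_{\rm dR}(J_X/L)$.
Pullback along the iterated Verschiebung $J_X^{(p^n)}\to J_X$ is an $L$-linear map $\Ver^n:H\to H^{(p^n)}$.
Its kernel is horizontal, by functoriality of the Gauss--Manin connection.
The map $\Ver$ has image $E^{(p)}$, it restricts to the Cartier operator on $E$, and $(\ker\Ver)^\perp=\ker\Ver$.
These three facts can be checked over $\overline{L}$, where $H$ becomes the Dieudonn\'e module of $J_X[p]$; see \cite[\S5]{Oda} and \cite{O2}.
The ranks $\rho_n=\dim\Ver^n(E)$ form a non-increasing sequence, which starts at $\rho_0=g$ and stabilizes at $f_X$. Moreover,
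\begin{equation}\label{Erank}
a_X=\dim(E\cap\ker\Ver)\qquad\text{and}\qquad\dim\Ver^n(H)=\rho_{n-1}\quad\text{for }n\geq 1.
\end{equation}

\section{The Conormal Space of a $p$-Rank Stratum}\label{Sconormal}

In this section, $0\leq f<g$ and $\Gamma$ is an irreducible component of $V_{g,f}\cap\cS$, with its reduced structure.
Let $X/L$ be its generic curve and $Q$ its conormal space.

\subsection{Products of differentials}

\begin{lemma}\label{Lproduct}
Let $W\subset H$ be horizontal. If $\alpha\in E\cap W$ and $\beta\in E\cap W^\perp$, then $\alpha\beta\in Q$.
\end{lemma}

\begin{proof}
For every $\partial$ we have $\nabla_\partial\alpha\in W$, so $\langle\nabla_\partial\alpha,\beta\rangle=0$. Now apply \eqref{EKS}.
\end{proof}

\begin{lemma}\label{Lomega}
The curve $X$ has $p$-rank $f$, and $\codim(\Gamma,\cS)=g-f$.
There are a horizontal subspace $W\subset H$ and a nonzero form $\omega\in E$ such that
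\[
E\cap W^\perp=L\omega\qquad\text{and}\qquad Q\subset\omega E.
\]
\end{lemma}

\begin{proof}
Let $n$ be the least integer with $\rho_n=f_X$. Then $n\geq 1$, since $f_X<g$.
Put $W=\ker\Ver^n$ and $N=E\cap W$, so that $\dim N=g-f_X$.
By \eqref{Erank}, $\dim\Ver^n(H)=\rho_{n-1}>\rho_n=\dim\Ver^n(E)$.
Hence $E+W\neq H$, and so $E\cap W^\perp=(E+W)^\perp$ is nonzero.

Let $\omega$ be any nonzero element of $E\cap W^\perp$.
Lemma \ref{Lproduct} gives $\omega N\subset Q$. Together with \eqref{Epurity}, this shows that
\[
g-f\ \leq\ g-f_X\ =\ \dim\omega N\ \leq\ \dim Q\ \leq\ g-f.
\]
Thus $f_X=f$, $\codim(\Gamma,\cS)=g-f$ and $Q=\omega N$.

If $\omega'$ is another nonzero element of $E\cap W^\perp$, then also $Q=\omega'N$.
Multiplication by the function $\omega'/\omega$ therefore preserves the nonzero finite-dimensional space $Q$.
So this function is algebraic over $L$, and hence constant.
\end{proof}

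\subsection{The zeros of $\omega$}

\begin{lemma}\label{Lreduced}
The form $\omega$ vanishes to order at most one at each closed point of $X$.
\end{lemma}

\begin{proof}
Suppose that $\omega$ vanishes to order at least two at $P$.
Let $U_0$ be the complement of the zeros of $\omega$, and let $U_1$ be an affine open containing all of these zeros.
Choose $u\in\cO_X(U_1)$ such that $du$ does not vanish at $P$; this is possible because $\Omega_X(U_1)$ is generated by exact forms.

If $\cS=\cH_g$, we also arrange that $\iota(U_1)=U_1$ and $\iota^*u=-u$.
Namely, take $U_1$ to be an affine model $y^2=h(x)$ with no zero of $\omega$ above $x=\infty$.
The forms $dy$ and $y\,dx=d(xy)-x\,dy$ have no common zero on $U_1$, so either $u=y$ or $u=xy$ will do.

Consider the vector field $\xi=u/\omega$ on $U_0\cap U_1$.
It is $\iota$-invariant in the hyperelliptic case, so in both cases its class $[\xi]\in H^1(X,\cT_X)$ is tangent to $\cS$.
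For $\beta\in E$, the product of $\xi$ and $\omega\beta$ is the $1$-form $u\beta$.
This form is regular on $U_1$, so its class in $H^1(X,\Omega_X)$ is zero.
Thus $[\xi]$ annihilates $\omega E$, which contains $Q$.
It follows that $[\xi]=\kappa(\partial)$ for some $\partial\in\Der_k(L)$.

Choose lifts $D_0$ and $D_1$ of $\partial$ with $D_1-D_0=\xi$. By \eqref{EGM},
\[
\nabla_\partial\omega=[(D_0\omega,\ D_1\omega,\ u)]=[(D_0\omega,\ D_1\omega-du,\ 0)].
\]
So $\nabla_\partial\omega$ lies in $E$, and its restriction to $U_1$ is $D_1\omega-du$.
It also lies in the horizontal subspace $W^\perp$, and so it equals $c\,\omega$ for some $c\in L$ by Lemma \ref{Lomega}. Therefore
\[
du=D_1\omega-c\,\omega\qquad\text{on }U_1.
\]
Write $\omega=t^2\theta$, where $t$ is a uniformizer at $P$ and $\theta$ is regular at $P$.
Then $D_1\omega=2t\,D_1(t)\,\theta+t^2D_1\theta$ vanishes at $P$.
Hence $du$ vanishes at $P$, contrary to the choice of $u$.
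\end{proof}

\section{Results for Arbitrary $p$-Rank}\label{Sresults}

\subsection{The generic $a$-number is $1$}

\begin{theorem}\label{Tmain}
Let $g\geq 2$ and $0\leq f<g$. Let $\cS=\cM_g$, or let $p\geq 3$ and $\cS=\cH_g$.
Every component of $V_{g,f}\cap\cS$ has codimension $g-f$ in $\cS$, and its generic curve $X$ has $f_X=f$ and $a_X=1$.
Thus, geometrically,
\[
J_X[p]\cong(\mathbb{Z}/p\oplus\mu_p)^f\oplus I_{g-f}.
\]
\end{theorem}

\begin{proof}
The codimension and the $p$-rank are given by Lemma \ref{Lomega}.
Let $\eta$ be a nonzero element of $E\cap\ker\Ver$.
Since $\ker\Ver$ is horizontal and is its own orthogonal complement, Lemma \ref{Lproduct} shows that $\eta^2\in Q\subset\omega E$.
So $\eta$ vanishes at every zero of $\omega$.
By Lemma \ref{Lreduced}, $\divi(\eta)\geq\divi(\omega)$, and hence $\eta\in L\omega$.
This proves that $a_X\leq 1$, and equality holds because $f_X<g$.
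The last statement follows from Section \ref{Sgroup}.
\end{proof}

The loci in the theorem are non-empty for all $g$ and $f$, by \cite[Thm.\ 2.3]{FvdG} and \cite[Thm.\ 1]{GP}.
So the smooth curves of genus $g$ with $p$-rank $f$ and $a$-number $1$ form a family of dimension $2g-3+f$.
For $p\geq 3$, the hyperelliptic ones form a family of dimension $g-1+f$.
Taking $f=g-2$ and $f=g-3$ recovers Theorems 4.1, 4.2 and 4.3 of \cite{P}, with the dimensions $3g-5$, $2g-3$ and $3g-6$ stated there.

\subsection{The case of $a$-number $2$}

Let $T_{g,2}$ denote the closed locus of curves with $a$-number at least $2$.

\begin{corollary}\label{Ca2}
With $\cS$ as in Theorem \ref{Tmain}, every component $Z$ of $T_{g,2}\cap\cS$ has codimension $3$ in $\cS$.
Its generic curve has $p$-rank $g-2$ and $a$-number $2$.
\end{corollary}

\begin{proof}
Over $\cS$, the spaces $E$ and $\ker\Ver$ form Lagrangian subbundles of the de Rham bundle.
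Locally, choose a Lagrangian complement to both.
Then $\ker\Ver$ is the graph of a symmetric $g\times g$ matrix whose corank is the $a$-number.
The symmetric matrices of corank at least $2$ form an irreducible variety of codimension $3$ in an affine space, so $\codim(Z,\cS)\leq 3$.

Let $f\leq g-2$ be the generic $p$-rank of $Z$.
By Theorem \ref{Tmain}, $Z$ is properly contained in a component of $V_{g,f}\cap\cS$, so $\codim(Z,\cS)\geq g-f+1\geq 3$.
Therefore the codimension is $3$ and $f=g-2$, which forces the generic $a$-number to be $2$.
\end{proof}

If $p\geq 5$, then $T_{g,2}\cap\cM_g$ is non-empty by \cite[Cor.\ 4]{GP}, and we obtain the family of dimension $3g-6$ in \cite[Cor.\ 4.5(2)]{P}.
The case $\cS=\cH_3$ answers \cite[Question 5.3]{P} affirmatively.

\begin{remark}
The same proof applies to the moduli space $\overline{\cM}_g$ of stable curves, as in \cite[Cor.\ 4.5(1)]{P}.
The two Lagrangian subbundles extend to the logarithmic de Rham bundle (compare \cite[\S5]{EG}), and every generic point of a $p$-rank stratum of $\overline{\cM}_g$ is a smooth curve \cite[Lemma 3.2]{AP}.
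\end{remark}

\section{Remarks on the hypotheses and the method}\label{Sremarks}

\subsection{The field $L$}

It matters that $L$ is a separable closure, rather than an algebraic closure.
A perfect field has no nonzero derivations, and Lemma \ref{Lreduced} can fail over $\overline{L}$.
Indeed, the proof of Theorem \ref{Tmain} shows that $\omega$ is killed by the Cartier operator, so if $p=2$ then all its zeros over $\overline{L}$ have even order.
Over $L$, they are simple zeros at points with inseparable residue field.
This is why characteristic $2$ needs no separate treatment for $\cM_g$.

\subsection{The hyperelliptic locus in characteristic $2$}

For $\cH_g$, the hypothesis $p\geq 3$ is used to view the cotangent space as a space of quadratic differentials, and to choose the function $u$ in Lemma \ref{Lreduced}.
It cannot be removed: if $p=2$, every hyperelliptic curve with $p$-rank $0$ has $a$-number $\lfloor (g+1)/2\rfloor$ \cite[\S5.3]{P}.

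\subsection{Scope of the infinitesimal method}

The argument describes the generic points of a locus, but it does not show that the locus is non-empty.
For this reason the existence statements in Section \ref{Sresults} rely on \cite{FvdG} and \cite{GP}, as they do in \cite{P}.
For the same reason, we have not revisited the separate construction in \cite[\S4.4]{P}, by \'etale covers, of curves with $p$-rank $g-3$ and $a$-number at least $2$.

\end{document}
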